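\documentclass{article}
\usepackage{amsfonts}
\usepackage{amsmath}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\begin{document}

\title{Hyperbolic metrics are detected by the unmarked length spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a closed negatively curved surface having the Length Spectrum (LS) of a hyperbolic surface is itself hyperbolic. In every dimension $n\geq3$ we show that a negatively curved locally symmetric metric is determined up to isometry by LS among all negatively curved metrics on the same manifold. Here LS is taken with multiplicities but without a marking. No pinching or closeness is assumed, and negative curvature may be weakened to the Anosov property of the geodesic flow. It is enough that the counting functions of closed geodesics agree up to an error with less than half their exponential growth rate. The main step is a density bound for Pollicott-Ruelle resonances of contact Anosov flows that requires no gap between bands. It implies that LS determines whether the Liouville measure has maximal entropy, and in that case determines the volume.
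\end{abstract}

\section{Introduction}

By a theorem of Huber (\cite{H}, see also \cite{Bu}), two closed orientable hyperbolic surfaces have the same Laplace Spectrum (LaS) exactly when they have the same Length Spectrum (LS), the list of lengths of closed geodesics with multiplicities. How much of this survives when the curvature varies has been asked ever since; see the introduction of Plaut's paper \cite{P} for this circle of questions and for several spectra contained in LS. In one direction it suffices to assume that \emph{one} of the surfaces is hyperbolic. The heat invariants show that a surface with the LaS of a hyperbolic surface has constant curvature. The other direction is harder, because LS has no heat invariants. It is not even clear that LS knows the volume. In this paper we prove the other direction, together with a version in all dimensions.

Manifolds will be smooth, closed, connected and Riemannian. We call $M$ \textit{Anosov} if its geodesic flow is Anosov, as it is when the sectional curvature is negative. An Anosov manifold has no conjugate points, and each non-trivial free homotopy class contains exactly one closed geodesic (\cite{Kl}). So LS is the same as the Minimum Length Spectrum discussed in \cite{P}, with each length counted once for each free homotopy class. Knowing LS is equivalent to knowing the number $\mathcal{N}_{M}(L)$ of oriented primitive closed geodesics of length at most $L$, for every $L$.

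Much is known if LS is \textit{marked}, meaning that one is told which length belongs to which class. The marked spectrum determines a negatively curved surface (Otal \cite{O}, Croke \cite{Cr}), and it determines a locally symmetric metric among negatively curved ones (Hamenst\"{a}dt \cite{Ha}). For the unmarked spectrum in variable curvature we know of two results, both recent. DeWitt, Durham, Marshall Reber and O'Hare (\cite{DDMO}) proved local rigidity for negatively curved metrics whose lengths are exponentially separated. Closest to our work, Humbert (\cite{Hu}) proved that a strictly $\frac{1}{9}$-pinched negatively curved surface with the LS of a hyperbolic surface is hyperbolic, and deduced local rigidity of hyperbolic surfaces. Our main result is global, needs no pinching, and holds in every dimension.

\begin{theorem}
\label{main}Let $M_{0}$ be a locally symmetric $n$-manifold of negative curvature, and let $h$ be the topological entropy of its geodesic flow. Let $M$ be an Anosov $n$-manifold with the same LS as $M_{0}$, or more generally one such that
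\begin{equation}
\mathcal{N}_{M}(L)-\mathcal{N}_{M_{0}}(L)=O(e^{\theta L})\quad\text{for some }\theta<\frac{h}{2}.\label{hyp}
\end{equation}
Then

\begin{enumerate}
\item $\vol(M)=\vol(M_{0})$, and the Liouville measure of $M$ has maximal entropy.

\item If $n=2$ then $M$ has the same constant curvature as $M_{0}$.

\item If $n\geq3$ and $\pi_{1}(M)\cong\pi_{1}(M_{0})$ then $M$ is isometric to $M_{0}$.
\end{enumerate}
\end{theorem}

For surfaces we obtain Huber's theorem with only one side assumed hyperbolic.

\begin{corollary}
\label{huber}Let $M_{0}$ be an orientable hyperbolic surface. An orientable Anosov surface has the same LS as $M_{0}$ if and only if it has the same LaS as $M_{0}$. Up to isometry there are only finitely many such surfaces, and for generic $M_{0}$ there is only $M_{0}$ itself.
\end{corollary}

\begin{remark}
When $n\geq3$ and nothing is assumed about $\pi_{1}(M)$, isometry can fail (Example \ref{sunada}), but one expects $M$ to be locally symmetric. We do not prove this. By Theorem \ref{main}.1 it is a consequence of Katok's entropy conjecture, which asserts that the Liouville measure has maximal entropy only in the locally symmetric case. We also use multiplicities in an essential way, and make no claim about the set of lengths alone.
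\end{remark}

The proof goes through the Ruelle zeta function
\[
\zeta_{M}(s):=\prod_{\gamma}(1-e^{-s\ell(\gamma)}),
\]
where $\gamma$ runs over the oriented primitive closed geodesics. It depends only on LS, and it continues meromorphically to $\mathbb{C}$ (\cite{GLP}, \cite{DZ}). For a meromorphic function $f$, let $\nu(f;\sigma,Y)$ be the number of zeros minus the number of poles of $f$ with $\re s\geq\sigma$ and $0\leq\im s\leq Y$. For a hyperbolic surface the zeros of $\zeta_{M}$ on the line $\re s=\frac{1}{2}$ come from LaS and obey Weyl's law. We show that such a line of zeros at half the entropy is exceptional.

\begin{theorem}
\label{zeta}There is a constant $c_{n}>0$ with the following property. If $M$ is an Anosov $n$-manifold with topological entropy $h$, then for all small $\delta>0$,
\[
\lim_{Y\rightarrow\infty}\frac{\nu(\zeta_{M};\frac{h}{2}-\delta,Y)}{Y^{n}}=
\begin{cases}
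c_{n}\vol(M) & \text{if the Liouville measure has maximal entropy,}\\
0 & \text{otherwise.}
\end{cases}
\]
\end{theorem}

The zeros and poles of $\zeta_{M}$ are Pollicott-Ruelle resonances of the flow on certain vector bundles. Faure and Tsujii (\cite{FT1}, \cite{FT2}) showed that resonances lie in vertical bands, and they determined the distribution of resonances in a band that is isolated from the others. Their work is also drawn on in \cite{Hu}. In general the bands overlap, and this is the difficulty we have to overcome. We do so with an upper bound, Theorem \ref{count}, that ignores the band structure. Near height $Y$ we cut the unit tangent bundle into about $Y^{n-1}$ tubes of width $Y^{-1/2}$, and write the time $T$ transfer operator as a matrix indexed by the tubes. In the most important case a row of this matrix has about $J$ entries of size about $1$, where $J$ is the unstable Jacobian. The trace norm is therefore controlled by the average of $J^{1/2}$. This average grows strictly more slowly than $e^{hT/2}$ unless the Liouville measure has maximal entropy. In that remaining case, an identity for exterior powers reduces the count to an isolated band, where the Weyl law of \cite{FT2} applies.

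\begin{remark}
Localization at the scale $Y^{-1/2}$ is taken from Faure-Tsujii, and Sobolev norms adapted to cones from Baladi-Tsujii (\cite{BT}). The bound $O(Y^{n-1})$ for the number of resonances in a unit window is due to Datchev, Dyatlov and Zworski (\cite{DDZ}). Theorem \ref{count} replaces $O$ by $o$ to the right of an explicit line. It is in the spirit of results of Sj\"{o}strand (\cite{Sj}) and Anantharaman (\cite{An}) for damped waves, and of Naud (\cite{Na}) for convex cocompact surfaces.
\end{remark}

\section{Basic Constructions}

Let $M$ be an Anosov $n$-manifold and put $d:=n-1$. On the unit tangent bundle $SM$ we have the geodesic flow $\varphi_{t}$, its generator $X$, the contact form $\alpha$, and the Liouville probability measure $\mu$. There is a continuous invariant splitting $\ker\alpha=E^{u}\oplus E^{s}$ into bundles of rank $d$, and there is $\lambda>0$ such that
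\[
\Vert D\varphi_{t}|_{E^{s}}\Vert,\ \Vert D\varphi_{-t}|_{E^{u}}\Vert\leq Ce^{-\lambda t}\qquad(t\geq0).
\]
We write $J_{t}(x):=|\det D\varphi_{t}|_{E^{u}(x)}|$. The notation $A\asymp B$ means that $A/B$ lies between two positive constants. Since $d\alpha$ pairs $E^{u}$ with $E^{s}$, we have $|\det D\varphi_{t}|_{E^{s}(x)}|\asymp J_{t}(x)^{-1}$. The topological entropy is denoted by $h$. For a closed orbit $\gamma$, $D_{\gamma}$ is the linearized return map on $\ker\alpha$.

\begin{definition}
A lift of the flow is a smooth Hermitian vector bundle $F$ over $SM$ with a smooth one-parameter group of linear maps $\Phi_{t}(x):F_{x}\rightarrow F_{\varphi_{t}x}$. Its threshold is
\[
b(F):=\limsup_{T\rightarrow\infty}\frac{1}{T}\log\int_{SM}\Vert\Phi_{T}(x)\Vert\,J_{T}(x)^{-1/2}\,d\mu(x).
\]
\end{definition}

A lift acts on distributional sections by $(U_{t}u)(\varphi_{t}x)=\Phi_{t}(x)u(x)$, and we write $U_{t}=e^{-t\mathbf{X}}$. For $s\in\mathbb{C}$ let $V(s)$ be the space of distributional sections $u$ such that $(\mathbf{X}+s)^{k}u=0$ for some $k$, and such that the wave front set of $u$ lies in the annihilator of $\mathbb{R}X\oplus E^{u}$. If $V(s)\neq0$ then $s$ is called a \textit{resonance}. The space $V(s)$ is invariant under $U_{t}$, whose only eigenvalue there is $e^{st}$. Let $\Phi_{\gamma}$ be the return map of $F$ around $\gamma$, and for large $\re s$ define
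\[
Z_{F}(s):=\exp\Big(-\sum_{\gamma}\sum_{m\geq1}\frac{e^{-sm\ell(\gamma)}\tr\Phi_{\gamma}^{m}}{m\,|\det(I-D_{\gamma}^{m})|}\Big).
\]
We will use two published theorems about these objects. For the first, see \cite{FS}, \cite{DZ} and, for general bundles, \cite{DG}.

\begin{theorem}
\label{det}$Z_{F}$ extends to an entire function, whose order of vanishing at $s$ is $\dim V(s)$. The real parts of the resonances are bounded above. For every $\sigma$ there is $r_{0}$ such that $V(s)$ lies in the Sobolev space of order $-r_{0}$ whenever $\re s\geq\sigma$.
\end{theorem}

Let $Z_{\mathbf{1}}$ be the function belonging to the trivial line bundle with the trivial action. If $J_{t}\asymp e^{ht}$, then the first band of \cite{FT2} is the line $\re s=-\frac{h}{2}$, and all other bands lie in $\re s\leq-\frac{h}{2}-\lambda$. So the first band is isolated. The band theorem of \cite{FT2} and its Weyl law for isolated bands, summed over windows, give the following.

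\begin{theorem}
[Faure-Tsujii]\label{weyl}There is $c_{n}>0$, depending only on $n$, such that if $J_{t}\asymp e^{ht}$ for $t\geq0$, then for all small $\delta>0$,
\[
\nu(Z_{\mathbf{1}};-\tfrac{h}{2}-\delta,Y)=c_{n}\vol(M)Y^{n}+o(Y^{n}).
\]
\end{theorem}

The next lemma is a standard consequence of the thermodynamic formalism (\cite{BR}, \cite{FH}).

\begin{lemma}
\label{thermo}Let $p:=\limsup\frac{1}{T}\log\int J_{T}^{1/2}d\mu$. If $\mu$ does not have maximal entropy then $p<\frac{h}{2}$. If it does, then $J_{t}\asymp e^{ht}$, $p=\frac{h}{2}$, and $|\det D_{\gamma}|_{E^{u}}|=e^{h\ell(\gamma)}$ for every closed orbit $\gamma$.
\end{lemma}

\begin{proof}
The function $\psi:=\frac{d}{dt}\log J_{t}|_{t=0}$ is H\"{o}lder, the pressure of $-\psi$ is $0$, and $\mu$ is its unique equilibrium state. Cover $SM$ by the Bowen balls around a maximal separated set for time $T$. On the ball around $x$ we have $J_{T}\asymp J_{T}(x)$, and by the Volume Lemma the ball has measure $\asymp J_{T}(x)^{-1}$. Hence $p$ is at most the pressure of $-\psi/2$. If $m$ is the equilibrium state of $-\psi/2$ and $h_{m}$ is its entropy, this pressure equals
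\[
\tfrac{1}{2}h_{m}+\tfrac{1}{2}\Big(h_{m}-\int\psi\,dm\Big)\leq\frac{h}{2}.
\]
Equality forces both $h_{m}=h$ and $m=\mu$, which proves the first statement. If $\mu$ has maximal entropy then $0$ and $-\psi$ have the same equilibrium state. So $\psi$ is cohomologous to a constant, which must be $h$, and the remaining statements follow.
\end{proof}

Let $o$ be the orientation line bundle of $E^{u}$, which is flat. For $0\leq k\leq2d$ let $F_{k}$ be the complexification of $\Lambda^{k}(\ker\alpha)\otimes o$, with the lift induced by $D\varphi_{t}$.

\begin{lemma}
\label{factor}We have $\zeta_{M}=\prod_{k}Z_{F_{k}}^{(-1)^{k+d}}$ and $b(F_{k})\leq p-\lambda|k-d|$. Moreover, the line bundle $\Lambda^{d}E^{u}\otimes o$ has a continuous invariant complement in $F_{d}$ on which $\Vert\Phi_{t}\Vert\leq CJ_{t}e^{-\lambda t}$ for $t\geq0$.
\end{lemma}

\begin{proof}
Let $D=D_{\gamma}^{m}$, and let $\epsilon$ be the sign of $\det D|_{E^{u}}$, which is the action of $D$ on $o$. The sign of $\det(I-D)$ is $(-1)^{d}\epsilon$, so
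\[
|\det(I-D)|=\sum_{k}(-1)^{k+d}\epsilon\tr\Lambda^{k}D.
\]
This gives the product formula. Next, $\Lambda^{k}(\ker\alpha)$ is the sum of the invariant bundles $\Lambda^{i}E^{u}\otimes\Lambda^{j}E^{s}$ with $i+j=k$. All singular values of $D\varphi_{t}|_{E^{u}}$ are at least $C^{-1}e^{\lambda t}$, and their product is $J_{t}$. So on this summand the norm is at most $CJ_{t}e^{-\lambda(d-i+j)t}$. The other statements follow because $d-i+j\geq|k-d|$, and $d-i+j=0$ only for $\Lambda^{d}E^{u}$.
\end{proof}

\section{Cones and Hyperbolic Maps}

This section takes place in $\mathbb{R}^{d}\times\mathbb{R}^{d}$, with points $z=(z_{1},z_{2})$ and frequencies $\xi=(\xi_{1},\xi_{2})$. Functions may be vector valued. We write $\langle\xi\rangle=(1+|\xi|^{2})^{1/2}$. Put $k_{0}:=2d+1$ and fix $r>k_{0}+d$. Constants may depend on $r$, on the balls that contain the supports, and on fixed cutoff functions. For $c>0$ define
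\[
\mathcal{C}_{c}:=\{|\xi_{2}|\leq c|\xi_{1}|\},\qquad w_{c}(\xi):=\langle\xi\rangle^{r}\langle\dist(\xi,\mathcal{C}_{c})\rangle^{-2r}.
\]
Then $\langle\xi\rangle^{-r}\leq w_{c}\leq\langle\xi\rangle^{r}$. We have $w_{c}\asymp\langle\xi\rangle^{r}$ within bounded distance of $\mathcal{C}_{c}$. For $c^{\prime}>c$ we have $w_{c}\asymp\langle\xi\rangle^{-r}$ within bounded distance of the complement of $\mathcal{C}_{c^{\prime}}$. For $k\in\{0,k_{0}\}$ let $H_{c}^{k}$ be the Hilbert space of tempered distributions with norm $\Vert\langle\xi\rangle^{k}w_{c}\widehat{v}\Vert_{L^{2}}$, and put $H:=H_{1}^{0}$.

Since distance functions are $1$-Lipschitz, $w_{c}(\xi+\xi^{\prime})\leq C\langle\xi^{\prime}\rangle^{3r}w_{c}(\xi)$. It follows that these spaces are preserved, with uniform bounds, by translations, by multiplication by $e^{i\xi\cdot z}$ for bounded $\xi$, and by multiplication by a fixed $\eta\in C_{c}^{\infty}$. It also follows that for such $\eta$, and for $v$ supported in a fixed ball,
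\begin{equation}
\Vert\eta e^{i\xi\cdot z}\Vert_{H_{c}^{k}}\leq C\langle\xi\rangle^{k}w_{c}(\xi),\qquad|\widehat{v}(\xi)|\leq\frac{C\Vert v\Vert_{H_{c}^{k}}}{\langle\xi\rangle^{k}w_{c}(\xi)}.\label{point}
\end{equation}
For the second bound, write $v$ as a cutoff times $v$ and apply Cauchy-Schwarz to the resulting convolution.

For functions of $(z,t)$ we use the spaces $\mathcal{H}:=L^{2}(\mathbb{R}_{t};H)$ and $\mathcal{H}^{+}:=W^{2,2}(\mathbb{R}_{t};H_{1}^{k_{0}})$.

\begin{lemma}
\label{nuclear}On elements supported in a fixed compact set, the inclusion $\mathcal{H}^{+}\rightarrow\mathcal{H}$ is of trace class.
\end{lemma}

\begin{proof}
Expand $v$ in a Fourier series on a large cube and multiply by a fixed cutoff that equals $1$ near the compact set. By (\ref{point}), the coefficient of $e^{i(\xi\cdot z+\omega t)}$ is a functional on $\mathcal{H}^{+}$ of norm at most $C\langle\omega\rangle^{-2}\langle\xi\rangle^{-k_{0}}w_{1}(\xi)^{-1}$. The cut off exponential has norm at most $Cw_{1}(\xi)$ in $\mathcal{H}$. The products are summable over the lattice of frequencies, since $k_{0}>2d$.
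\end{proof}

The next lemma is a uniform version of the invariance of Sobolev wave front sets.

\begin{lemma}
\label{diffeo}Let $B$ be a ball. There is $N$ such that if $\kappa:B\rightarrow\mathbb{R}^{2d}$ is close enough to the identity in $C^{N}$ and $a$ is smooth with support in a fixed smaller ball, then
\[
\Vert a\cdot(v\circ\kappa)\Vert_{H_{1}^{k}}\leq C\Vert a\Vert_{C^{N}}\Vert v\Vert_{H_{2}^{k}}\qquad(k\in\{0,k_{0}\}).
\]
\end{lemma}

\begin{proof}
Let $\Vert\cdot\Vert_{(m)}$ be the usual Sobolev norm of order $m$. Take Fourier multipliers $\Pi_{1},\Pi_{2}$ of order $0$ as follows. The symbol of $\Pi_{1}$ is supported in $\mathcal{C}_{3/2}$ and equals $1$ on $\mathcal{C}_{5/4}\cap\{|\xi|\geq1\}$. The symbol of $\Pi_{2}$ is supported in $\mathcal{C}_{2}$ and equals $1$ on $\mathcal{C}_{7/4}\cap\{|\xi|\geq1\}$. Then
\[
\Vert f\Vert_{H_{1}^{k}}\leq C(\Vert\Pi_{1}f\Vert_{(k+r)}+\Vert f\Vert_{(k-r)}),\qquad\Vert\Pi_{2}v\Vert_{(k+r)}+\Vert v\Vert_{(k-r)}\leq C\Vert v\Vert_{H_{2}^{k}}.
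\]
The operator $Sv:=a\cdot(v\circ\kappa)$ has norm at most $C\Vert a\Vert_{C^{N}}$ on the Sobolev spaces of orders $k\pm r$. So it remains to bound $\Pi_{1}S(I-\Pi_{2})$ from order $k-r$ to order $k+r$. Its kernel in frequency space is the product of the two symbols with
\[
(2\pi)^{-2d}\int a(z)e^{i(\xi^{\prime}\cdot\kappa(z)-\xi\cdot z)}dz.
\]
Where the symbols are not zero and $|\xi|+|\xi^{\prime}|$ is large, the gradient of the phase has size $\asymp|\xi|+|\xi^{\prime}|$, because $D\kappa$ is close to $I$. Integration by parts gives as much polynomial decay as is needed once $N$ is large.
\end{proof}

\begin{lemma}
[Linear Splitting]\label{linear}Let $A=A_{1}\oplus A_{2}$ be an invertible linear map with $\Vert A_{1}\Vert\leq\varsigma$ and $\Vert A_{2}^{-1}\Vert\leq\varsigma$, where $\varsigma\leq\frac{1}{2}$, and let $\eta\in C_{c}^{\infty}$. There are linear operators $K$ and $R$ such that for $v\in H$ supported in a fixed ball, $\eta\cdot(v\circ A)=Kv+Rv$ and
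\[
\Vert Kv\Vert_{H_{2}^{k_{0}}}\leq C|\det A_{2}|^{-1}\Vert v\Vert_{H},\qquad\Vert Rv\Vert_{H_{2}^{0}}\leq C\varsigma^{r}|\det A|^{-1/2}\Vert v\Vert_{H}.
\]
The constant does not depend on $A$ or $\varsigma$.
\end{lemma}

\begin{proof}
Write $\xi^{\prime}:=A^{\top}\xi$, so that $|\xi_{1}^{\prime}|\leq\varsigma|\xi_{1}|$ and $|\xi_{2}|\leq\varsigma|\xi_{2}^{\prime}|$. We have
\[
\eta\cdot(v\circ A)=(2\pi)^{-2d}\int\widehat{v}(\xi)\,\eta e^{i\xi^{\prime}\cdot z}\,d\xi.
\]
Let $Kv$ be the integral over
\[
\Sigma:=\{\xi:|\xi_{2}|\leq|\xi_{1}|+1\text{ and }3|\xi_{1}^{\prime}|\leq|\xi_{2}^{\prime}|+1\},
\]
and let $Rv$ be the rest. On $\Sigma$ we have $w_{1}(\xi)\asymp\langle\xi\rangle^{r}$ and $w_{2}(\xi^{\prime})\asymp\langle\xi^{\prime}\rangle^{-r}$. Both parts of (\ref{point}) then give
\[
\Vert Kv\Vert_{H_{2}^{k_{0}}}\leq C\Vert v\Vert_{H}\int\langle\xi_{1}\rangle^{-r}\langle A_{2}^{\top}\xi_{2}\rangle^{k_{0}-r}d\xi\leq C|\det A_{2}|^{-1}\Vert v\Vert_{H}.
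\]

We claim that $w_{2}(\xi^{\prime})\leq C\varsigma^{r}w_{1}(\xi)$ off $\Sigma$. Suppose first that $|\xi_{2}|>|\xi_{1}|+1$. Then $3|\xi_{1}^{\prime}|\leq3\varsigma^{2}|\xi_{2}^{\prime}|\leq|\xi_{2}^{\prime}|$, and so
\[
w_{2}(\xi^{\prime})\leq C|\xi_{2}^{\prime}|^{-r}\leq C\varsigma^{r}|\xi_{2}|^{-r}\leq C\varsigma^{r}\langle\xi\rangle^{-r}\leq C\varsigma^{r}w_{1}(\xi).
\]
Suppose next that $3|\xi_{1}^{\prime}|>|\xi_{2}^{\prime}|+1$. Then $|\xi_{2}|\leq3\varsigma^{2}|\xi_{1}|\leq|\xi_{1}|$, so $\xi\in\mathcal{C}_{1}$ and
\[
w_{2}(\xi^{\prime})\leq\langle\xi^{\prime}\rangle^{r}\leq C|\xi_{1}^{\prime}|^{r}\leq C\varsigma^{r}|\xi_{1}|^{r}\leq C\varsigma^{r}w_{1}(\xi).
\]
This proves the claim. The bound for $R$ follows from the change of variables $\xi\mapsto\xi^{\prime}$ in the $L^{2}$ norm and the boundedness of multiplication by $\eta$.
\end{proof}

\section{Counting Resonances}

This section is devoted to the following theorem. The proof uses only that the flow is Anosov and preserves a contact form.

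\begin{theorem}
\label{count}Let $F$ be a lift of the flow and $\sigma>b(F)$. Then the number of resonances with $\re s\geq\sigma$ and $Y\leq\im s\leq Y+1$, counted with multiplicity, is $o(Y^{d})$ as $Y\rightarrow\infty$. In particular, $\nu(Z_{F};\sigma,Y)=o(Y^{n})$.
\end{theorem}

Choose $C_{0}$ such that $\Vert\Phi_{T}\Vert$ and $J_{T}$ are $O(e^{C_{0}T})$. Then fix $r>k_{0}+d$ such that $r\geq r_{0}$ (Theorem \ref{det}) and
\begin{equation}
2C_{0}-r\lambda<\sigma.\label{r}
\end{equation}
There will be two large parameters, a time $T$ and the height $Y$. We put $\varepsilon:=Y^{-1/2}$. \emph{The constants $C$ and those implied by $\asymp$ do not depend on $T$ or $Y$}, but each estimate is asserted only when $T$ is large and $Y$ is large depending on $T$. The symbol $o(1)$ refers to $Y\rightarrow\infty$ with $T$ fixed, and is uniform in all indices.

Let $\Omega$ be the standard symplectic form on $\mathbb{R}^{2d}$. By Darboux's Theorem, for some small $t_{0}>0$ there are finitely many charts $(q,t)\in D\times(-10t_{0},10t_{0})$ on $SM$, with $D\subset\mathbb{R}^{2d}$ a ball, in which
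\[
\alpha=dt+\tfrac{1}{2}\Omega(q,dq),\qquad X=\partial_{t},
\]
together with a subordinate partition of unity whose functions have compact support in $D\times(-t_{0},t_{0})$. Over each chart we trivialize $F$ by a frame that is invariant under $\Phi_{t}$. We may assume that charts and frames extend smoothly past their boundaries. The bundles $E^{u}$ and $E^{s}$ project to complementary subspaces of $\mathbb{R}^{2d}$, which depend continuously on $q$ and not at all on $t$.

Fix $\vartheta\in C_{c}^{\infty}(\mathbb{R}^{2d})$ whose integer translates sum to $1$. An index $i$ will consist of a chart and a point $q_{i}\in\varepsilon\mathbb{Z}^{2d}$. Let $\rho_{i}$ be $\vartheta((q-q_{i})/\varepsilon)$ times the partition function of the chart, and discard the indices with $\rho_{i}=0$. Then $\sum\rho_{i}=1$, and $\rho_{i}$ is supported in a tube
\[
B_{i}:=\{|q-q_{i}|\leq C\varepsilon,\ |t|\leq t_{0}\}.
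\]
The tubes have measure $\asymp Y^{-d}$, and each point lies in at most $C$ of them. Choose linear maps $Q_{i}:\mathbb{R}^{d}\times\mathbb{R}^{d}\rightarrow\mathbb{R}^{2d}$ with $\Vert Q_{i}^{\pm1}\Vert\leq C$, taking the first factor to $E^{u}$ and the second to $E^{s}$ at $q_{i}$. Define rescaled coordinates $z$ and a phase $S_{i}$ by
\[
q=q_{i}+\varepsilon Q_{i}z,\qquad S_{i}:=t+\tfrac{1}{2}\Omega(q_{i},q).
\]
In the coordinates $(z,t)$ the functions $\rho_{i}$ have uniformly bounded supports and derivatives. Note that
\begin{equation}
\alpha-dS_{i}=\tfrac{1}{2}\Omega(q-q_{i},dq).\label{gauge}
\end{equation}
For a distributional section $u$, let $u_{i}$ be $e^{iYS_{i}}\rho_{i}u$ written in the coordinates $(z,t)$. Let $\mathcal{H}_{i}\subset\mathcal{H}$ consist of the elements supported in $\supp\rho_{i}$, and let $\mathfrak{H}$ be the Hilbert sum of the $\mathcal{H}_{i}$. Finally, let $V$ be the sum of the spaces $V(s)$ with $\re s\geq\sigma$ and $Y\leq\im s\leq Y+1$. Our task is to bound $\dim V$.

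\begin{lemma}
\label{embed}The map $u\mapsto(u_{i})$ embeds $V$ in $\mathfrak{H}$.
\end{lemma}

\begin{proof}
The map is injective because $\sum\rho_{i}=1$. In a chart $\mathbf{X}=\partial_{t}$, so $u\in V$ is a finite sum of terms $t^{k}e^{-st}u_{s,k}(q)$. Each $u_{s,k}$ is obtained by integrating $u$ against a test function of $t$. So it is locally of Sobolev order $-r$, and its wave front set annihilates $E^{u}$. By uniform continuity of $E^{u}$, over $B_{i}$ and in the coordinates $z$ this wave front set misses $\mathcal{C}_{2}$. Since $w_{1}\asymp\langle\xi\rangle^{-r}$ off $\mathcal{C}_{2}$, we get $u_{i}\in\mathcal{H}_{i}$.
\end{proof}

For the resonances in question, $s-iY$ lies in a fixed bounded set. So we may fix $\beta\in C_{c}^{\infty}(-t_{0},t_{0})$, independent of $Y$, with $|\int\beta(t)e^{(s-iY)t}dt|\geq\frac{1}{2}$ for all of them. The operator
\[
\mathcal{A}:=\int\beta(t)e^{-iYt}U_{T+t}\,dt
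\]
preserves $V$, and \emph{all of its eigenvalues on $V$ have modulus at least $\frac{1}{2}e^{\sigma T}$}. For $v\in\mathcal{H}_{j}$ we regard $e^{-iYS_{j}}v$ as a section of $F$ and define $\mathcal{L}_{ij}v:=(\mathcal{A}(e^{-iYS_{j}}v))_{i}$. Then
\begin{equation}
(\mathcal{A}u)_{i}=\sum_{j}\mathcal{L}_{ij}u_{j}.\label{matrix}
\end{equation}
Pick a point $y_{i}\in\varphi_{-T}(B_{i})$. On $\varphi_{-T}(B_{i})$ we have
\begin{equation}
\Vert\Phi_{T}\Vert\asymp\Vert\Phi_{T}(y_{i})\Vert,\qquad J_{T}\asymp J_{T}(y_{i}).\label{const}
\end{equation}
Indeed, moving along the flow for a bounded time changes these quantities by bounded factors, while across the tube they are almost constant once $\varepsilon$ is small.

\begin{lemma}
[Block Estimate]\label{block}We have $\mathcal{L}_{ij}=K_{ij}+R_{ij}$, where both terms map $\mathcal{H}_{j}$ to $\mathcal{H}_{i}$ and
\[
\Vert K_{ij}\Vert_{\mathcal{H}_{j}\rightarrow\mathcal{H}^{+}}\leq C\frac{\Vert\Phi_{T}(y_{i})\Vert}{J_{T}(y_{i})},\qquad\Vert R_{ij}\Vert\leq Ce^{(C_{0}-r\lambda)T}.
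\]
For fixed $i$, both terms vanish for all but $CJ_{T}(y_{i})$ indices $j$. For fixed $j$, both vanish for all but $Ce^{C_{0}T}$ indices $i$.
\end{lemma}

\begin{proof}
Call $(i,j)$ a \textit{linked} pair if some point $x_{0}\in B_{i}$ has $\varphi_{-T}x_{0}$ in the tube obtained from $B_{j}$ by allowing $|t|\leq2t_{0}$. For other pairs $\mathcal{L}_{ij}=0$ and we take $K_{ij}=R_{ij}=0$. Fix a linked pair and let $q_{0}$ be the $q$-coordinate of $x_{0}$. For small $\varepsilon$, $\varphi_{-T}$ takes $B_{i}$ into the chart of $j$, and has the form
\[
\varphi_{-T}(q,t)=(f(q),t+\tau(q))
\]
with $f$ symplectic. The lift $\Phi_{T}$, at the point $\varphi_{-T}(q,t)$, is given by a matrix $G(q)$ that is independent of $t$. For fixed $T$, all derivatives of $f$, $\tau$ and $G$ are bounded uniformly. Since $XS_{j}=1$, the integral defining $\mathcal{A}$ becomes convolution with $\beta$ in $t$. Hence, in the unscaled coordinates,
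\begin{equation}
(\mathcal{L}_{ij}v)(q,t)=\rho_{i}(q,t)G(q)e^{iY\Theta(q)}(\beta\ast v)(f(q),t+\tau(q)),\label{formula}
\end{equation}
where $\Theta:=S_{i}-S_{j}\circ\varphi_{-T}$ does not depend on $t$.

We first analyze the phase. Since $\varphi_{-T}$ preserves $\alpha$, (\ref{gauge}) gives
\[
d\Theta=\tfrac{1}{2}\Omega(f(q)-q_{j},df)-\tfrac{1}{2}\Omega(q-q_{i},dq).
\]
As $Df(q_{0})$ is symplectic, the form $\Omega(f(q)-f(q_{0}),df)-\Omega(q-q_{0},dq)$ vanishes to second order at $q_{0}$. Therefore
\[
\Theta(q)=\mathrm{const}+\tfrac{1}{2}\Omega(f(q_{0})-q_{j},f(q)-f(q_{0}))-\tfrac{1}{2}\Omega(q_{0}-q_{i},q-q_{0})+\Theta_{3}(q),
\]
where $\Theta_{3}$ vanishes to third order at $q_{0}$. Translate the rescaled coordinates $z$ of $i$ and $z^{\prime}$ of $j$ so that $q_{0}$ and $f(q_{0})$ become the origins. These are bounded translations, because $|q_{0}-q_{i}|$ and $|f(q_{0})-q_{j}|$ are at most $C\varepsilon$. For the same reason, and since $Y\varepsilon^{2}=1$,
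\begin{equation}
Y\Theta=\mathrm{const}+\xi^{\prime}\cdot z^{\prime}+\xi\cdot z+o(1),\qquad|\xi|,|\xi^{\prime}|\leq C.\label{phase}
\end{equation}
Here $z^{\prime}$ is the image of $z$ under $f$, and the error tends to $0$ in $C^{\infty}$ on bounded sets of $z$.

Next consider the map $z\mapsto z^{\prime}$. Up to $o(1)$ in $C^{\infty}$ on bounded sets, it is the linear map $Q_{j}^{-1}Df(q_{0})Q_{i}$. Now $Df(q_{0})$ takes the splitting at $q_{0}$ to the splitting at $f(q_{0})$, and these differ by $o(1)$ from the splittings at $q_{i}$ and $q_{j}$. Adjusting $Q_{i}$ and $Q_{j}$ by $o(1)$, we obtain $z^{\prime}=A\kappa(z)$, where $\kappa=\mathrm{id}+o(1)$ in $C^{\infty}$ on bounded sets, $A=A_{1}\oplus A_{2}$, and
\begin{equation}
\Vert A_{1}\Vert,\Vert A_{2}^{-1}\Vert\leq Ce^{-\lambda T},\qquad|\det A|\asymp1,\qquad|\det A_{2}|\asymp J_{T}(y_{i}).\label{A}
\end{equation}
Similarly, as functions of $z$, $\tau$ and $G$ differ from their values at $q_{0}$ by $o(1)$ in $C^{\infty}$. Moreover $|\tau(q_{0})|\leq3t_{0}$ and $\Vert G(q_{0})\Vert\asymp\Vert\Phi_{T}(y_{i})\Vert$.

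Let $v_{\omega}$ be the Fourier transform in $t$ of $e^{i\xi^{\prime}\cdot z^{\prime}}v$. It is supported in a fixed ball, and $\int\Vert v_{\omega}\Vert_{H}^{2}d\omega\leq C\Vert v\Vert_{\mathcal{H}}^{2}$. Fix $\eta\in C_{c}^{\infty}$ equal to $1$ on a large ball. By (\ref{formula}) and (\ref{phase}),
\[
(\mathcal{L}_{ij}v)(z,t)=\int\widehat{\beta}(\omega)\,a_{\omega}(z,t)\,\big(\eta\cdot(v_{\omega}\circ A)\big)(\kappa(z))\,d\omega.
\]
The amplitude $a_{\omega}$ is a constant times the product of $\rho_{i}$, $G$, $e^{i\omega(t+\tau)}$, and the exponential of the last two terms of (\ref{phase}). So it is supported in $\supp\rho_{i}$, and with $N$ as in Lemma \ref{diffeo},
\[
\Vert a_{\omega}\Vert_{C^{N+2}}\leq C\langle\omega\rangle^{N+2}\Vert\Phi_{T}(y_{i})\Vert.
\]
Define $K_{ij}$ and $R_{ij}$ by replacing $\eta\cdot(v_{\omega}\circ A)$ with $Kv_{\omega}$ and $Rv_{\omega}$ from Lemma \ref{linear}. Apply Lemma \ref{diffeo} for each $t$ to $a_{\omega}$ and its first two $t$-derivatives. Then use (\ref{A}), the rapid decay of $\widehat{\beta}$, and Cauchy-Schwarz in $\omega$. This gives the two norm estimates.

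Finally we count linked pairs. Fix $i$ and one of the finitely many charts, and suppose that $i$ is linked to some $j$ in that chart. By the description of $f$ above, every such $q_{j}$ lies within $C\varepsilon$ of one ellipsoid. This ellipsoid has $d$ semiaxes at most $C\varepsilon$. The other $d$ are at most $C\varepsilon$ times the singular values of $A_{2}$, all of which exceed $1$. So there are at most $C|\det A_{2}|\leq CJ_{T}(y_{i})$ such points of $\varepsilon\mathbb{Z}^{2d}$. The same argument with $\varphi_{T}$ in place of $\varphi_{-T}$ bounds the number of $i$ linked to a given $j$ by $C\sup J_{T}\leq Ce^{C_{0}T}$.
\end{proof}

\begin{proof}
[Proof of Theorem \ref{count}]Let $\mathcal{K}$ and $\mathcal{R}$ be the operators on $\mathfrak{H}$ with blocks $K_{ij}$ and $R_{ij}$. By Lemma \ref{block}, Schur's test and (\ref{r}), for large $T$ we have
\[
\Vert\mathcal{R}\Vert\leq Ce^{(2C_{0}-r\lambda)T}\leq\tfrac{1}{4}e^{\sigma T}.
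\]
By Cauchy-Schwarz, the $i$-th row of $\mathcal{K}$, as an operator $\mathfrak{H}\rightarrow\mathcal{H}^{+}$, has norm at most
\[
\Big(\sum_{j}\Vert K_{ij}\Vert^{2}\Big)^{1/2}\leq C\Vert\Phi_{T}(y_{i})\Vert J_{T}(y_{i})^{-1/2}.
\]
By Lemma \ref{nuclear}, the same bound holds for its trace norm as an operator $\mathfrak{H}\rightarrow\mathcal{H}_{i}$. We add up the rows. Using (\ref{const}), the measure and bounded overlap of the tubes, and the invariance of $\mu$, we get
\[
\Vert\mathcal{K}\Vert_{\mathrm{tr}}\leq CY^{d}\int\Vert\Phi_{T}\Vert J_{T}^{-1/2}d\mu.
\]

By Lemma \ref{embed} and (\ref{matrix}), we may regard $V$ as a subspace of $\mathfrak{H}$ that is invariant under $\mathcal{K}+\mathcal{R}$, and on which $\mathcal{K}+\mathcal{R}=\mathcal{A}$. Take an orthonormal basis $\{e_{l}\}$ of $V$ in which $\mathcal{A}$ is triangular. The diagonal entries are the eigenvalues, so
\[
\tfrac{1}{2}e^{\sigma T}\dim V\leq\sum_{l}|\langle(\mathcal{K}+\mathcal{R})e_{l},e_{l}\rangle|\leq\Vert\mathcal{K}\Vert_{\mathrm{tr}}+\tfrac{1}{4}e^{\sigma T}\dim V.
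\]
Thus for every large $T$,
\[
\limsup_{Y\rightarrow\infty}\frac{\dim V}{Y^{d}}\leq Ce^{-\sigma T}\int\Vert\Phi_{T}\Vert J_{T}^{-1/2}d\mu.
\]
The left side does not depend on $T$. The right side tends to $0$ as $T\rightarrow\infty$, because $\sigma>b(F)$. This proves the first statement, and the second follows by summing over unit windows.
\end{proof}

\section{Properties of the Zeta Function}

We can now prove the results stated in the Introduction.

\medskip

\begin{proof}
[Proof of Theorem \ref{zeta}]Suppose that $\mu$ does not have maximal entropy. By Lemmas \ref{thermo} and \ref{factor}, $b(F_{k})\leq p<\frac{h}{2}-\delta$ for all $k$ when $\delta$ is small. Theorem \ref{count} applies to every factor of $\zeta_{M}$, so the limit is $0$.

Now suppose that $\mu$ has maximal entropy, and let $\delta<\lambda$ be small. For $k\neq d$ we have $b(F_{k})\leq\frac{h}{2}-\lambda$, so Theorem \ref{count} still applies to these factors. Let $G$ be the bundle $F_{d}$ with the lift $e^{-ht}\Phi_{t}$. Then $Z_{G}(s)=Z_{F_{d}}(s+h)$, and therefore
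\begin{equation}
\nu(\zeta_{M};\tfrac{h}{2}-\delta,Y)=\nu(Z_{G};-\tfrac{h}{2}-\delta,Y)+o(Y^{n}).\label{shift}
\end{equation}

We would like to replace $G$ by its invariant line bundle $\Lambda^{d}E^{u}\otimes o$. That bundle need not be smooth, so we use exterior powers instead. By Lemma \ref{thermo}, the return map $G_{\gamma}$ of $G$ around any closed orbit is the identity on this line. Hence for all $m\geq1$,
\[
\sum_{l\geq0}(-1)^{l}\tr\Lambda^{l}G_{\gamma}^{m}=\det(I-G_{\gamma}^{m})=0.
\]
Substituting into the definition of the functions $Z$, we get
\[
Z_{G}=Z_{\mathbf{1}}\prod_{l\geq2}Z_{\Lambda^{l}G}^{(-1)^{l}},
\]
first for large $\re s$ and then everywhere. By Lemma \ref{factor} and $J_{t}\asymp e^{ht}$, the largest singular value of the lift on $G$ is bounded for $t\geq0$, and all the others are $O(e^{-\lambda t})$. So for $l\geq2$ the lift on $\Lambda^{l}G$ has norm $O(e^{-\lambda t})$, and $b(\Lambda^{l}G)\leq-\frac{h}{2}-\lambda$. By Theorem \ref{count} we may replace $Z_{G}$ by $Z_{\mathbf{1}}$ in (\ref{shift}), and Theorem \ref{weyl} finishes the proof.
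\end{proof}

\begin{proof}
[Proof of Theorem \ref{main}]The topological entropy is the exponential growth rate of the number of closed orbits (\cite{FH}). So by (\ref{hyp}), $M$ also has entropy $h$. We may assume that $\theta>0$. For $\re s>h$, integration by parts gives
\[
\log\zeta_{M}(s)-\log\zeta_{M_{0}}(s)=-\int_{0}^{\infty}\frac{s\,(\mathcal{N}_{M}(L)-\mathcal{N}_{M_{0}}(L))}{e^{sL}-1}\,dL.
\]
The integrand vanishes for small $L$, and by (\ref{hyp}) the integral is holomorphic for $\re s>\theta$. Hence $\zeta_{M}$ and $\zeta_{M_{0}}$ have the same zeros and poles in this half plane, which contains $\re s\geq\frac{h}{2}-\delta$ for small $\delta$. The Liouville measure of $M_{0}$ has maximal entropy, since its unstable Jacobian is constant. So the limit in Theorem \ref{zeta} is $c_{n}\vol(M_{0})>0$ for $M_{0}$, and hence also for $M$. Applying Theorem \ref{zeta} to $M$ proves the first part.

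The second part now follows from a classical argument of Katok (\cite{K}) and Manning (\cite{Ma}), which we recall in order to include Anosov metrics. The geodesic curvature $k$ of the unstable horocycles is a continuous function on $SM$. It satisfies $Xk+k^{2}+\mathsf{K}=0$, where $\mathsf{K}$ is the Gauss curvature. By Pesin's formula, the entropy of $\mu$ is $\int k\,d\mu$. By Gauss-Bonnet, $\int k^{2}d\mu=-2\pi\chi(M)/\vol(M)$, and in particular $\chi(M)<0$. Katok proved that $h^{2}\geq-2\pi\chi(M)/\vol(M)$ for every metric on such a surface (pass to the orientation cover if necessary). Since $\mu$ has entropy $h$,
\[
\int k^{2}d\mu\leq h^{2}=\Big(\int k\,d\mu\Big)^{2}.
\]
So $k\equiv h$ and $\mathsf{K}\equiv-h^{2}$, which is the curvature of $M_{0}$.

For the third part we use the theorem of Besson, Courtois and Gallot (\cite{BCG}; see also \cite{Ru} for the Cayley plane). Its equality case says the following. Let $n\geq3$, and suppose there is a map of degree $\pm1$ from an oriented $n$-manifold to an oriented locally symmetric $n$-manifold of negative curvature. If the two manifolds have the same volume and the same volume entropy, then the map is homotopic to an isometry. Our $M$ has no conjugate points. So it is aspherical, and its volume entropy is $h$ (\cite{FM}). The isomorphism of fundamental groups is then induced by a homotopy equivalence $M\rightarrow M_{0}$. If $M_{0}$ is orientable we are done by the first part. Otherwise the equivalence lifts to the orientation covers, which are therefore isometric. Then $M$ is locally isometric to $M_{0}$, and Mostow rigidity applies.
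\end{proof}

\begin{proof}
[Proof of Corollary \ref{huber}]If $M$ has the LS of $M_{0}$, it is hyperbolic by Theorem \ref{main}.2. If $M$ has the LaS of $M_{0}$, then the first three heat invariants show that the area, $\int\mathsf{K}$ and $\int\mathsf{K}^{2}$ agree with those of $M_{0}$. Hence $\int(\mathsf{K}+1)^{2}=0$, and again $M$ is hyperbolic. In either case Huber's theorem applies. The last sentence of the corollary then reduces to the finiteness theorem of McKean and the generic rigidity theorem of Wolpert (\cite{W}) for hyperbolic surfaces; both are proved in \cite{Bu}.
\end{proof}

\section{Examples}

\begin{example}
Let $M_{0}$ be an orientable hyperbolic surface with Selberg zeta function $Z$, so that $\zeta_{M_{0}}(s)=Z(s)/Z(s+1)$. In $\re s>0$ the denominator has no zeros, and the zeros of the numerator are the $s$ such that $s(1-s)$ belongs to LaS. By Weyl's law, $\nu(\zeta_{M_{0}};\frac{1}{2}-\delta,Y)\sim\vol(M_{0})Y^{2}/4\pi$. Thus $c_{2}=1/4\pi$. This also shows that Theorem \ref{main}.2 for such $M_{0}$, and Corollary \ref{huber}, do not depend on Theorem \ref{weyl}. They need only the vanishing case of Theorem \ref{zeta}.
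\end{example}

\begin{example}
\label{sunada}There are non-isometric hyperbolic surfaces with the same LS (Vign\'{e}ras \cite{V}), so the conclusion of Theorem \ref{main}.2 cannot be improved to isometry. Sunada's method gives non-isometric hyperbolic $3$-manifolds with the same LS (see \cite{Re}). So the hypothesis on the fundamental group in Theorem \ref{main}.3 cannot simply be omitted. On the other hand, Reid (\cite{Re}) showed that a hyperbolic surface isospectral to an arithmetic one is commensurable with it. By Corollary \ref{huber}, every orientable Anosov surface with the LS of an orientable arithmetic surface is commensurable with that surface. This removes the pinching hypothesis from Corollary 1.5 of \cite{Hu}.
\end{example}

\begin{example}
Some restriction on the exponent in (\ref{hyp}) is necessary. Suppose an orientable hyperbolic surface has first positive eigenvalue at least $\frac{3}{16}$. Then the prime geodesic theorem gives $\mathcal{N}(L)=\mathrm{li}(e^{L})+O(e^{3L/4})$ (\cite{Bu}). By Selberg's eigenvalue bound and the Jacquet-Langlands correspondence, this applies to closed congruence surfaces, whose areas are unbounded. So the equality of volumes in Theorem \ref{main}.1 fails if $\theta=\frac{3h}{4}$ is allowed.
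\end{example}

\begin{example}
Farrell and Jones (\cite{FJ}) constructed negatively curved manifolds $M$, with curvature as close to $-1$ as desired, that are homeomorphic but not diffeomorphic to a hyperbolic manifold $M_{0}$. By Theorem \ref{main}.3, no Anosov metric on such an $M$ has the LS of $M_{0}$, or even satisfies (\ref{hyp}). In these examples the unmarked lengths of closed geodesics distinguish the standard smooth structure from the exotic one.
\end{example}

\end{document}
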